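\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rmk}[lem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Power-Saving Weyl Laws for Integrable Systems]{Power-Saving Weyl Laws for Analytic Completely Integrable Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

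\begin{abstract}
On a closed Riemannian $n$-manifold the remainder in the Weyl law, pointwise or integrated, is $\mathcal O(\lambda^{n-1})$. When the geodesic flow is completely integrable one expects to save a power of $\lambda$, and Bourgain predicted such a saving for the size of eigenfunctions. Proofs have been available for special families of metrics, usually under nondegeneracy hypotheses.

Here, we treat all real-analytic metrics with analytic Liouville integrals, with no restriction on the singularities of the moment map. We prove that the Weyl law holds with a power saving if and only if there is no open set on which the flow is isochronous and nearly periodic. Under the same condition we obtain sup-norm bounds of the optimal order for spectral windows of polynomially small width, away from a proper analytic subset. If the flow is nowhere isochronous, the pointwise Weyl law also has a power saving off that subset. On surfaces the only exceptions are metrics all of whose geodesics are closed, and self-focal points. Examples include ellipsoids of every dimension with distinct axes.
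\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Remainders in Weyl Laws}
Let $(M,g)$ be a closed, connected Riemannian manifold of dimension $n\ge2$. Let $\lambda_j$ be the eigenvalues of $P=\sqrt{-\Delta_g}$, with orthonormal eigenfunctions $\phi_j$. The integrated and pointwise Weyl remainders are defined by
\[
\#\{j:\lambda_j\le\lambda\}=c_n\vol(M)\lambda^n+R(\lambda),\qquad
\sum_{\lambda_j\le\lambda}|\phi_j(x)|^2=c_n\lambda^n+R(x,\lambda),
\]
where $(2\pi)^nc_n$ is the volume of the unit ball in $\R^n$. Both are $\mathcal O(\lambda^{n-1})$ \cite{Hor68}, and hence $\|\phi_j\|_{L^\infty}=\mathcal O(\lambda_j^{(n-1)/2})$. The round sphere saturates all three bounds. If closed geodesics, respectively loops at $x$, form a null set, the remainders are $o(\lambda^{n-1})$ \cite{DG75,Saf88,SZ02}. Quantitative dynamical hypotheses give logarithmic gains \cite{Ber77,CG23,Zha26}.

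A bound $\mathcal O(\lambda^{n-1-\ve})$ with $\ve>0$, which we call a \emph{power saving}, is much rarer. The classical examples are integrable: flat tori, generic simple surfaces of revolution \cite{CdV80}, nondegenerate Liouville tori \cite{Lap09} and products of spheres \cite{IW21}. Bourgain \cite{Bou93} predicted that on a generic completely integrable manifold the eigenfunctions are $\mathcal O(\lambda^{(n-1)/2-\ve})$ on generic subsets. Chabert \cite{Cha25}, whose account of this prediction we follow, proved it for a class of surfaces of revolution. This leaves the question of which integrable metrics admit a power saving. We answer it in the analytic category.

\subsection{Analytic Integrable Systems}

\begin{defn}
A real-analytic $(M,g)$ is \emph{analytically integrable} if $p_1=|\xi|_g$ belongs to a family $p_1,\dots,p_n$ of real-analytic, Poisson commuting functions on $T^*M\setminus0$, homogeneous of degree one, with $dp_1\wedge\dots\wedge dp_n\not\equiv0$.
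\end{defn}

Homogeneous integrals of other degrees are included, after division by a power of $p_1$. No commuting quantizations of the $p_j$ are required.

The Hamilton fields $H_j$ of the $p_j$ generate a \emph{joint flow} $\Phi^s$, $s\in\R^n$, on $S^*M$, and $G^t=\Phi^{te_1}$ is the geodesic flow. Put
\[
F=(p_2,\dots,p_n):S^*M\to\R^{n-1},\qquad \cR=S^*M\setminus F^{-1}(\Sigma),
\]
where $\Sigma$ is the set of critical values of $F$. The set $\cR$ is open and dense. We call its connected components \emph{chambers}; there are finitely many. Each chamber is fibered by Liouville tori, which $s\mapsto\Phi^sz$ identifies with quotients $\R^n/\tau\Z^n$. Locally the \emph{period matrix} $\tau$ can be chosen to depend analytically on the torus. In the angles $\theta=\tau^{-1}s\in\R^n/\Z^n$ the geodesic flow is $\theta\mapsto\theta+t\omega$, with \emph{frequency vector} $\omega=\tau^{-1}e_1$.

\begin{defn}
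A chamber is \emph{isochronous} if $\omega$ is locally constant on it. It is \emph{nearly periodic} if it is isochronous and, for every $N$, there are arbitrarily large $t$ with $\dist(t\omega,\Z^n)\le t^{-N}$.
\end{defn}

\begin{rmk}\label{rmk:iso}
A chamber is isochronous as soon as the line $\R\omega$ is constant near one of its tori. Indeed, in the actions $I_j=\oint\xi\,dx$ we have $p_1=h(I)$ with $h$ homogeneous of degree one, and $\omega=\nabla h$. If $\nabla h=f\omega_0$ with $\omega_0$ fixed, Euler's identity gives $h=f\,\omega_0\cdot I$, and differentiating gives $\nabla f=0$. Analytic continuation does the rest. Note also that in an isochronous chamber the differential of $G^t:S^*M\to S^*M$ is bounded along each orbit.
\end{rmk}

For pointwise statements we use the \emph{fiber rank condition} of Eswarathasan, Greenleaf and Keeler \cite{EGK24}, which goes back to Tacy \cite{Tac19}.

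\begin{defn}
Let $J=|\det(\partial_{\xi_k}p_j)|$ on $S^*M$, computed in orthonormal coordinates on the fibers. Let $Z$ be the set of $x\in M$ such that $J\equiv0$ on $S_x^*M$.
\end{defn}

Thus $x\notin Z$ means that the fiber rank condition holds at a single covector over $x$. The set $Z$ is closed and analytic, and it is proper. To see the latter, note that along a geodesic in a Liouville torus the projections of the $H_j$ to $M$ span a Lagrangian space of Jacobi fields. They are therefore independent except at isolated times.

\subsection{Statement of main results}

\begin{thm}\label{thm:global}
Let $(M,g)$ be analytically integrable. Then $R(\lambda)=\mathcal O(\lambda^{n-1-\ve})$ for some $\ve>0$ if and only if no chamber is nearly periodic.
\end{thm}

\begin{thm}\label{thm:point}
Let $(M,g)$ be analytically integrable.

\textup{(a)} Suppose that no chamber is nearly periodic, and let $K\subset M\setminus Z$ be compact. There are $\ve,C>0$ such that
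\begin{equation}\label{eq:cluster}
\sup_{x\in K}\sum_{|\lambda_j-\lambda|\le\eta}|\phi_j(x)|^2\le C\eta\lambda^{n-1},\qquad \lambda\ge1,\quad\lambda^{-\ve}\le\eta\le1.
\end{equation}
In particular, $\|\phi_j\|_{L^\infty(K)}=\mathcal O(\lambda_j^{(n-1-\ve)/2})$ for every choice of eigenbasis.

\textup{(b)} Suppose that no chamber is isochronous. For every $x\in M\setminus Z$ there is $\ve=\ve(x)>0$ such that $R(x,\lambda)=\mathcal O_x(\lambda^{n-1-\ve})$.
\end{thm}

When (b) applies, it shows that \eqref{eq:cluster} has a matching lower bound for large $\lambda$, after $\ve$ is decreased. On surfaces the hypotheses can be stated without reference to the integrals. A point $x$ is \emph{self-focal} if $G^\ell(S^*_xM)\subset S_x^*M$ for some $\ell\ne0$.

\begin{thm}\label{thm:surf}
Let $(M,g)$ be an analytically integrable surface with at least one geodesic that is not closed. Then no chamber is isochronous, and $Z$ is the set of self-focal points. Consequently $R(\lambda)$ has a power saving, $R(x,\lambda)$ has one at each point that is not self-focal, and \eqref{eq:cluster} holds on every compact set of such points.
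\end{thm}

\begin{cor}\label{cor:torus}
For every analytically integrable metric on the two-torus or the Klein bottle, \eqref{eq:cluster} holds with $K=M$. In particular $\|\phi_j\|_{L^\infty(M)}=\mathcal O(\lambda_j^{1/2-\ve})$ for some $\ve>0$.
\end{cor}

\begin{rmk}
If all geodesics are closed, then $R(\lambda)\neq o(\lambda^{n-1})$ \cite{DG75}. At a self-focal point, $R(x,\lambda)\ne o(\lambda^{n-1})$ \cite{Saf88}. So on an analytically integrable surface each remainder either has maximal order or is smaller by a power of $\lambda$. Section \ref{sec:noexp} shows that $\ve$ cannot be chosen independently of $g$.
\end{rmk}

\subsection{Discussion of the theorems}

\subsubsection{New information and implications}
Volovoy \cite{Vol90} and Ivrii \cite{Ivr98} showed that $R(\lambda)$ has a power saving if the linearized flow and the measure of the almost closed orbits obey polynomial bounds. The difficulty is to verify such bounds near the singular levels of $F$. These levels may be very degenerate, and they may carry hyperbolic orbits. Theorem \ref{thm:global} needs no assumption on them and no twist condition.

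The closest predecessor of Theorem \ref{thm:point} is \cite{Cha25}. There \eqref{eq:cluster} is proved with $\ve=1/32$, away from the poles, for an open set of symmetric surfaces of revolution with one equator. Analogues are conjectured there for quantum completely integrable manifolds and for the pointwise Weyl law. Chabert and Colin de Verdi\`ere \cite{CCdV25} obtain better eigenfunction bounds on generic simple spheres of revolution away from the poles and the equator, and on the disk. They note that a hyperbolic closed geodesic forces a microlocal cutoff in their method. The polynomial bounds of \cite{GT20,WX26} concern \emph{joint} eigenfunctions of commuting operators. The asymptotics of \cite{EGK24} are microlocalized and have remainder $\mathcal O(\lambda^{n-1})$. Theorem \ref{thm:point} applies to all eigenfunctions, in every dimension, without a cutoff. Our exponents are not explicit, so we do not improve the numerical exponents known for special families.

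\subsubsection{Future questions}
For $n\ge3$ we do not decide whether an isochronous chamber can exist when the flow is not periodic. This does happen for Katok's nonreversible Finsler metrics \cite{Kat73}. For $n\ge3$ we also prove nothing at points of $Z$. Finally, we do not prove that Theorem \ref{thm:point}(b) is locally uniform in $x$.

\subsection{Outline of the proof}
As in \cite{EGK24}, which builds on \cite{CdV79}, we straighten all $n$ Hamiltonians at once, so that the joint flow becomes a translation. Under the fiber rank condition the joint time $s$ is then a coordinate on $M$. We make this normal form quantitative near the singular levels (Section \ref{sec:nf}) and continue it around the tori. A geodesic loop of length $t$ on the level $F=c$ then solves
\begin{equation}\label{eq:loop}
te_1=\sigma(c)+\tau(c)k,\qquad k\in\Z^n,
\end{equation}
where $\sigma$ is the joint time between two sheets of the torus over $x$.

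The entries of $\sigma$ and $\tau$ are polynomials in subanalytic functions and their logarithms. This fact and \eqref{eq:loop} appear in the recent proof by Chen and Jiang \cite{CJ26} that analytically integrable geodesic flows have zero entropy. They count exact solutions, whereas we must measure approximate ones. The key point is that, as $k$ varies, the right side of \eqref{eq:loop} stays in a single finite-dimensional space of functions. Section \ref{sec:sub} proves a sublevel set estimate on such a space, valid up to the singular levels. Section \ref{sec:ret} deduces that returns are rare.

Sections \ref{sec:long} and \ref{sec:taub} pass to the spectrum by the method of \cite{Vol90,Ivr98}. For \eqref{eq:cluster} we only bound the number of returns of each geodesic, in the spirit of the nonrecurrence conditions of \cite{STZ11,CG23}. The converse half of Theorem \ref{thm:global} uses the quantized normal form. Section \ref{sec:surf} treats surfaces.

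\subsection{Notation}
\begin{itemize}
\item $\pi:S^*M\to M$ is the projection. We give $S^*M$ the Sasaki metric and write $d$ for distance on either space.
\item $\mu_x$ is surface measure on $S_x^*M$, $d\mu=d\mu_x\,dx$, and $|E|$ is Lebesgue measure.
\item $\delta(z)=\dist(F(z),\Sigma)$ and $\cR_r=\{\delta\ge r\}$. These are invariant under $\Phi^s$.
\item $t_0=\frac1{10}\min(1,\operatorname{inj}M)$, and $I_l=((l-1)t_0,(l+1)t_0)$ for $l\in\Z$.
\item For a vector or matrix $\tau$ with $n$ rows, $\tau_*$ is obtained by deleting the first row.
\item $C$, $N$ and $\kappa$ are positive constants that may change from line to line.
\end{itemize}

\section{Examples}

\subsection{Liouville tori and surfaces of revolution}
Corollary \ref{cor:torus} applies to $(U_1(x_1)-U_2(x_2))(dx_1^2+dx_2^2)$ for all analytic periodic $U_1>U_2$. Theorem \ref{thm:surf} applies to every analytic surface of revolution with a nonclosed geodesic, whatever the number and type of its equators.

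\subsection{Ellipsoids}
Let $M=\{\sum_{i=0}^nx_i^2/a_i=1\}$ with $0<a_0<\dots<a_n$, and put $D(u)=\prod(u-a_i)$. We recall Jacobi's integration of the flow; see \cite{Mos80}. In elliptic coordinates $u_j\in(a_{j-1},a_j)$, each unit covector determines a polynomial $Q(u)=\prod_{i=1}^{n-1}(u-b_i)$ through
\[
4\xi_j^2=-u_jQ(u_j)/D(u_j),\qquad 1\le j\le n.
\]
The coefficients of $Q$ extend to commuting analytic integrals, quadratic in $\xi$. On an open dense set, $DQ$ has $2n$ distinct positive roots. They are the endpoints of disjoint intervals $\Delta_1,\dots,\Delta_n$ in which the $u_j$ oscillate. Up to a constant invertible matrix, the actions are $\oint_{\gamma_j}y\,du$, where $y=\sqrt{uQ/D}$ and $\gamma_j$ is a small loop around $\Delta_j$.

We claim that no chamber is isochronous. Otherwise $p_1=\omega\cdot I$, so for some $v\neq0$ the sum $\sum v_j\oint_{\gamma_j}y\,du$ is constant for $b$ in an open set. Its derivatives in $b_1$ are nonzero multiples of the Taylor coefficients at $w=b_1$ of
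\[
\mathcal C(w)=\frac1{2\pi i}\sum_jv_j\oint_{\gamma_j}\frac{y\,du}{u-w}.
\]
Hence $\mathcal C=0$ inside the loop $\gamma_m$ enclosing $b_1$. The restriction of $\mathcal C$ to the exterior of the loops extends to a holomorphic function $\mathcal C_e$ on $\mathbb C\setminus\bigcup\Delta_j$. The jump formula on $\gamma_m$ gives $\mathcal C_e(w)^2=v_m^2\,wQ(w)/D(w)$. A square has no simple zero at $w=0$, so $v_m=0$ and $\mathcal C_e\equiv0$. The jumps of $\mathcal C_e$ across the $\Delta_j$ then give $v=0$, a contradiction.

Thus $R(\lambda)$ has a power saving and both parts of Theorem \ref{thm:point} apply. The formula for $\xi_j^2$ shows that $Z$ lies in the coordinate hyperplanes. For $n=2$ it consists of the four umbilics.

\subsection{Products}
Suppose that each of $M_1,M_2$ is a circle, or is analytically integrable by homogeneous polynomials in $\xi$. Then $M_1\times M_2$ is analytically integrable. Varying the ratio of the speeds in the two factors gives an unbounded orthogonal Jacobi field along almost every geodesic. By Remark \ref{rmk:iso}, no chamber is isochronous. So these products have the power saving asked for by Iosevich and Wyman \cite{IW21}.

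\subsection{There is no uniform exponent}\label{sec:noexp}
Let $g_0$ be the round metric on $\mathbb S^2$ and $g=(1+x_3^{2m})g_0$, with $m\ge3$. The equator and the meridians have different lengths. By \cite{GG81} some geodesic is not closed, so Theorem \ref{thm:surf} applies.

Let $V$ be the span of the spherical harmonics $Y_l^k$ with $l-l^{1-2/m}\le k\le l$. In the recurrence $x_3Y_l^k=a_{l+1,k}Y^k_{l+1}+a_{l,k}Y^k_{l-1}$ one has $a_{l,k}^2=(l^2-k^2)/(4l^2-1)$. Applying it $2m$ times gives $\|x_3^{2m}u\|\le Cl^{-2}\|u\|$ on $V$, and so $\|(\Delta_g+l(l+1))u\|\le C\|u\|$. Hence at least $l^{1-2/m}$ of the $\lambda_j$ lie within $C/l$ of $l+\frac12$, and $R(\lambda)\ne o(\lambda^{1-2/m})$.

\section{The Spectral Function and the Wave Kernel}

Let $U(t)=e^{-itP}$ and $\Lambda=1+P$. We define Sobolev norms using $\Lambda$, so that $U(t)$ preserves them. For $\psi\in C_c^\infty(\R)$,
\[
\wh\psi(P-\lambda)=\int\psi(t)e^{it\lambda}U(t)\,dt .
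\]
Fix a quantization $\Op:C^\infty(S^*M)\to\Psi^0_{cl}(M)$ by patching left quantizations in charts. After a smoothing correction, we may assume that $\Op(\chi\circ\pi)$ is multiplication by $\chi$ for $\chi\in C^\infty(M)$. We record three standard facts.

First, the terms in the composition formula are local, and its remainders are controlled by finitely many derivatives of the symbols. Thus, if $\supp q\cap\supp b=\emptyset$,
\begin{equation}\label{eq:disj}
\|\Op(q)\Op(a)^*\Op(b)\|_{H^{-n}\to H^n}\le C\|q\|_{C^N}\|a\|_{C^N}\|b\|_{C^N}.
\end{equation}
The norm on the left controls the supremum of the Schwartz kernel.

Second, uniformly in $x\in M$ and $\lambda\ge1$,
\begin{equation}\label{eq:local}
\sum_j\langle\lambda_j-\lambda\rangle^{-n-1}|\Op(a)^*\phi_j(x)|^2\le C\lambda^{n-1}\int|a|^2d\mu_x+C\lambda^{n-2}\|a\|_{C^N}^2 .
\end{equation}
Indeed, take $\psi$ supported near $0$ with $\wh\psi\ge0$ and $\wh\psi\ge1$ on $[-1,1]$. By the microlocal Weyl law \cite[\S5.2]{Sog14}, $\sum\wh\psi(\lambda_j-\lambda)|\Op(a)^*\phi_j(x)|^2$ equals a constant times $\lambda^{n-1}\int|a|^2d\mu_x$, plus $\mathcal O_a(\lambda^{n-2})$ uniformly in $x$. The error is a continuous Hermitian form in $a$, so it is $\mathcal O(\lambda^{n-2}\|a\|^2_{C^N})$ by the uniform boundedness principle. Summing over unit intervals gives \eqref{eq:local}.

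Third, let $m(\lambda)=\sum_{\lambda_j\le\lambda}w_j$, where either $w_j=1$ or $w_j=|\phi_j(x)|^2$, and let $c\lambda^n$ be the corresponding Weyl term. Fix $\rho$ with $\wh\rho\in C_c^\infty(-3t_0,3t_0)$ even and equal to $1$ on $[-2t_0,2t_0]$. The subprincipal symbol of $P$ vanishes, so integrating the expansion in \cite[Prop.~2.1]{DG75} gives
\begin{equation}\label{eq:smooth}
m*\rho(\lambda)=c\lambda^n+\mathcal O(\lambda^{n-2}\log\lambda).
\end{equation}

\section{Normal Forms for the Joint Flow}\label{sec:nf}

We embed $M$ and $S^*M$ analytically in Euclidean spaces, and ``subanalytic'' means globally subanalytic. A function is \emph{constructible} if it is a polynomial in subanalytic functions and logarithms of positive subanalytic functions. We use the following facts. For (S1) and (S2) see \cite{vdDM96}, for (S3) see \cite{YC04}, and (S4) is contained in \cite[Thm.~1.3]{CM11}.

\begin{enumerate}
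\item[(S1)] In a subanalytic family of sets, the number of connected components is bounded. The same holds for families defined by inequalities between constructible functions, since these are definable in the o-minimal structure $\R_{\rm an,exp}$. A continuous subanalytic map is subanalytically trivial over each piece of a finite subanalytic partition of its image, compatibly with any given subanalytic subset of its domain (Hardt's theorem).
\item[(S2)] A subanalytic function on an open set is analytic off a closed subanalytic null set, and its derivatives are subanalytic. A positive subanalytic function of $r>0$ exceeds some power $r^A$ for small $r$.
\item[(S3)] In a subanalytic family of subsets of a fixed ball in $\R^d$, each of dimension less than $d$, the $r$-neighborhoods have measure at most $Cr$ for $r\le1$.
\item[(S4)] If $f(c,u)$ is subanalytic and integrable in $u$ for each $c$, then $\int f(c,u)\,du$ is constructible.
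\end{enumerate}

By Sard's theorem, (S3) applies to $\Sigma$. The next lemma controls the chart in which the $H_j$ are coordinate fields.

\begin{lem}\label{lem:nf}
There are constants $A,A_m,C_m$ such that the following hold for all small $r>0$.

\textup{(a)} If $z\in\cR_r$, $F(z')=F(z)$ and $d(z,z')\le r^A$, then $z'=\Phi^sz$ with $|s|\le r^{-A}d(z,z')$.

\textup{(b)} If $z\in\cR_r$, $J(z)\ge r/2$ and $d(\pi z,x)\le r^A$, then $\Phi^sz\in S_x^*M$ for some $s$ with $|s|\le r^{-A}d(\pi z,x)$.

\textup{(c)} If $a$ is smooth near $\cR_r$ and $|t|\le1/r$, then $\|a\circ G^t\|_{C^m(\cR_r)}\le C_mr^{-A_m}\|a\|_{C^m(\cR_r)}$.
\end{lem}

\begin{proof}
By (S2), the minimum of $|dp_1\wedge\dots\wedge dp_n|$ on the compact set $\cR_r$ is at least a power of $r$. We use the inverse function theorem in the following form. Suppose a map has bounded $C^2$ norm and its differential at $0$ has an inverse of norm at most $L\geq1$. Then it is injective on a ball of radius $1/(CL)$, with $2L$-Lipschitz inverse, and the image contains the ball of radius $1/(CL)^2$ about the image of $0$.

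Apply this to $(s,v)\mapsto\Phi^s\exp_zv$ and to $v\mapsto F(\exp_zv)$, where $v\perp\ker dF_z$ and $L$ is a power of $1/r$. The first map gives $z'=\Phi^s\exp_zv$ with $|s|+|v|\le r^{-A}d(z,z')$. The second then forces $v=0$. This proves (a). For (b), apply it to $s\mapsto\pi\Phi^sz$, whose Jacobian at $0$ has absolute value $J(z)$.

For (c), let $Y_2,\dots,Y_n$ be the vector fields on $\cR$ that are orthogonal to the tori and satisfy $Y_jp_i=\delta_{ij}$. The frame $(H_k,Y_j)$ and its dual have $C^m(\cR_r)$ norms bounded by powers of $1/r$. The bracket $[H_1,Y_j]$ annihilates $F$, so it equals $\sum_kb_{jk}H_k$, and the $b_{jk}$ obey bounds of the same kind. Since $G^t$ preserves each $H_k$,
\begin{align*}
H_k(a\circ G^t)&=(H_ka)\circ G^t,\\
Y_j(a\circ G^t)&=(Y_ja)\circ G^t-\sum_k\Big(\int_0^tb_{jk}\circ G^u\,du\Big)(H_ka)\circ G^t .
\end{align*}
Now (c) follows by induction on $m$, applying the inductive hypothesis to $H_ka$, $Y_ja$ and $b_{jk}$.
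\end{proof}

Quantizing the normal form around a whole torus gives the Bohr--Sommerfeld quasimodes of Colin de Verdi\`ere. We need them in the following form.

\begin{prop}[\cite{CdV77}]\label{prop:qm}
Write $p_1=h(I)$ in a conic neighborhood of a Liouville torus. There are an open cone $\Gamma\neq\emptyset$ on which $h(I)\asymp|I|$, a vector $\vartheta\in\R^n$, and functions $u_k$, $k\in\Gamma\cap\Z^n$, with the following property. If $L$ is large and $(a_k)$ has finite support in $\{|k|\ge L\}$, then
\[
\Big\|\sum a_ku_k\Big\|\ge\tfrac12\|a\|_{\ell^2},\qquad
\Big\|\sum a_k\big(P-2\pi h(k+\vartheta)\big)u_k\Big\|\le CL^{-1}\|a\|_{\ell^2}.
\]
\end{prop}

\begin{proof}
We recall the construction. Homogeneous action-angle coordinates give a canonical transformation from $\mathbb T^n\times\Gamma_0$ into $T^*M\setminus0$, where $\Gamma_0$ is a convex open cone. The Maslov bundle of its graph is flat. Its holonomy is cancelled by that of a flat line bundle on $\mathbb T^n$, whose sections have an orthonormal basis $e^{2\pi i(k+\vartheta)\cdot\theta}$. Let $\mathcal F$ be a Fourier integral operator of order zero from these sections to $L^2(M)$ whose symbol, over a smaller cone, is a parallel unit section times the symplectic half-density. Over that cone $\mathcal F^*\mathcal F-I$ has order $-1$. So does $P\mathcal F-\mathcal Fh(D)$, by the transport formula \cite[Thm.~5.3.1]{DH72}, because the symbol is invariant and both subprincipal symbols vanish. Take $u_k=\mathcal Fe^{2\pi i(k+\vartheta)\cdot\theta}$ with $k$ in a still smaller cone $\Gamma$.
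\end{proof}

\section{Joint Times and Sublevel Sets}\label{sec:sub}

\subsection{Joint times}
The following is a version of the endpoint equation of \cite{CJ26}.

\begin{lem}\label{lem:times}
Let $W\subset\cR$ be subanalytic, possibly empty, and meet each level of $F$ in a finite set. Up to a null set, $F(\cR)$ is a finite union of connected open subanalytic sets $B$ with the following properties.

\textup{(i)} $F^{-1}(B)$ is a finite union of continuous families of tori $T_c$, $c\in B$. Each family has an analytic, constructible period matrix $\tau(c)$.

\textup{(ii)} For each family, the points of $W\cap T_c$ are given by finitely many analytic maps $w_i(c)$. For each pair $i,j$ there is an analytic, constructible $\sigma:B\to\R^n$ with $\Phi^{\sigma(c)}w_i(c)=w_j(c)$.
\end{lem}

\begin{proof}
Apply Hardt's theorem to $F|_\cR$, compatibly with $W$. This gives the families $T_c$ and subanalytic sections $w_i$. In one torus of each family, choose subanalytic loops forming a basis of its first homology, and subanalytic paths joining the $w_i$. The trivialization carries each of these to a subanalytic family of paths $\gamma(c,\cdot):[0,1]\to T_c$.

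Let $\varpi$ be the $\R^n$-valued one-form on $\cR$ with $\varpi(H_k)=e_k$ and $\varpi(Y_j)=0$. It is subanalytic, and it pulls back to $ds$ under each covering $s\mapsto\Phi^sz$. So the integrals $\int_0^1\varpi(\partial_u\gamma(c,u))\,du$ give the columns of $\tau$ and the vectors $\sigma$. They converge absolutely, because a subanalytic path in a compact torus has finite length. They are constructible by (S4). By (S2), all the maps are analytic after we discard a subanalytic null set and pass to components.
\end{proof}

\subsection{Sublevel sets}
Let $f$ range over a family of analytic functions on a bounded open subset of $\R^d$, the family being definable in $\R_{\rm an,exp}$. On a line parallel to the $i$th axis, the set $\{|f|\le s,\ |\partial_if|>s'\}$ consists of boundedly many intervals, each of length at most $2s/s'$. Hence
\begin{equation}\label{eq:vdc1}
|\{|f|\le s,\ |\partial_if|>s'\}|\le Cs/s' .
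\end{equation}
Apply this to successive derivatives with the thresholds $s,s^{1/2},s^{1/4},\dots$. For $|\alpha|\le k$ and $0<s<1$ we obtain
\begin{equation}\label{eq:vdc2}
|\{|f|\le s,\ |\partial^\alpha f|>s^{2^{-k}}\}|\le Cs^{2^{-k}} .
\end{equation}

\begin{lem}\label{lem:one}
If $f$ is constructible on a bounded subanalytic set $B\subset\R^d$, there are $C,\kappa>0$ such that
\[
|\{0<|f|\le s\}|+|\{|f|\ge1/s\}|\le Cs^\kappa,\qquad s>0.
\]
\end{lem}

\begin{proof}
At each stage we may discard a subanalytic null set and split $B$ into finitely many pieces. So we may assume that $B$ is open and connected, and that each subanalytic function in the expression for $f$ is analytic and has no zeros.

Suppose first that $f$ is subanalytic. By (S2), $r^A\le|f|\le r^{-A}$ at the points whose distance to $\partial B$ is at least $r$, for small $r$. Then (S3) gives the claim. Since $|\log u|\le u+1/u$, the bound on $|\{|f|\ge1/s\}|$ follows for every constructible $f$.

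For the other bound, write $f$ as a polynomial in $\log u_1,\dots,\log u_q$ with subanalytic coefficients. We induct lexicographically on its degree and its number of terms of top degree. Let $a$ be a coefficient of top degree and put $f_1=f/a$. One top coefficient of $f_1$ equals $1$, so the inductive hypothesis applies to each $\partial_if_1$. If these all vanish identically, then $f$ is a constant multiple of $a$ and we are done. Otherwise some $\partial_if_1$ vanishes only on a null set, and \eqref{eq:vdc1} gives
\[
|\{|f_1|\le s\}|\le|\{0<|\partial_if_1|\le s^{1/2}\}|+Cs^{1/2}\le Cs^\kappa,\qquad s<1 .
\]
Finally, $|f|\le s$ implies $|a|\le s^{1/2}$ or $|f_1|\le s^{1/2}$.
\end{proof}

We make this uniform by a Wronskian argument, of a kind familiar from Diophantine approximation on manifolds.

\begin{prop}\label{prop:sub}
Let $B\subset\R^d$ be bounded, open, connected and subanalytic. Let $V$ be a finite-dimensional normed space of analytic constructible functions on $B$. There are $C,\kappa>0$ such that
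\[
|\{|f|\le s\}|\le C(s/\|f\|)^\kappa,\qquad f\in V\setminus0,\quad s>0 .
\]
\end{prop}

\begin{proof}
We may assume that $\|f\|=1$ and that $s$ is small. Let $f_1,\dots,f_m$ be a basis of $V$. Their Taylor series at a point are linearly independent. So there are multi-indices $\alpha_i$, of length at most some $k$, with $D=\det(\partial^{\alpha_i}f_j)\not\equiv0$. The zeros of $D$ form a null set, and the entries of the matrix are constructible off a subanalytic null set.

By Lemma \ref{lem:one}, outside a set of measure $C\eta^\kappa$ we have $|D|\ge\eta$ and all entries are at most $1/\eta$. There Cramer's rule gives $\max_i|\partial^{\alpha_i}f|\ge\eta^m/C$. Choose $\eta$ with $\eta^m/C=2s^{2^{-k}}$ and apply \eqref{eq:vdc2}.
\end{proof}

The last lemma of this section transfers estimates from the values of $F$ to phase space.

\begin{lem}\label{lem:pull}
There is $N_0$ such that $\{z\in S_x^*M:F(z)=c,\ J(z)\ne0\}$ has at most $N_0$ points for all $x$ and $c$. Given a compact $K\subset M\setminus Z$, there are $C,\kappa>0$ such that, for all Borel $E\subset\R^{n-1}$,
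\[
\mu(F^{-1}E)\le C|E|^\kappa,\qquad \mu_x(S_x^*M\cap F^{-1}E)\le C|E|^\kappa\quad(x\in K).
\]
\end{lem}

\begin{proof}
Since $\nabla_\xi p_1$ is the unit normal to $S_x^*M$, the Jacobian of $F|_{S_x^*M}$ is $J$. So the sets in question are discrete, and (S1) gives $N_0$. By the area formula, the part of $S_x^*M\cap F^{-1}E$ where $J>s$ has measure at most $N_0|E|/s$.

The function $J^2$ is analytic and not identically zero, so Lemma \ref{lem:one} gives $\mu\{J\le s\}\le Cs^\kappa$. At each point over $K$, some derivative of $J^2$ along the sphere is nonzero, and it stays bounded below nearby. Compactness and \eqref{eq:vdc2} give $\mu_x\{J\le s\}\le Cs^\kappa$ uniformly on $K$. Take $s=|E|^{1/2}$.
\end{proof}

\section{Returns of the Geodesic Flow}\label{sec:ret}

\begin{lem}\label{lem:focal}
If some $x\notin Z$ is self-focal, then $G^t$ is periodic, and so every chamber is isochronous.
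\end{lem}

\begin{proof}
Let $G^\ell(S_x^*M)\subset S^*_xM$. There is a nonempty open set of values $c\notin\Sigma$ that are attained by $F|_{S_x^*M}$ and regular for it. For these $c$, the map $G^\ell$ permutes the at most $N_0$ points of $S_x^*M\cap F^{-1}(c)$. Thus $G^{N_0!\ell}$ fixes these points, and hence the tori through them. These tori fill an open set, so $G^{N_0!\ell}$ is the identity by analyticity.
\end{proof}

\begin{prop}\label{prop:ret}
Suppose that no chamber is nearly periodic, and let $\alpha\ge1$. There are $\beta\ge1$ and $C$ such that, for all large $T$ and all $x\in M$, there is a Borel set $E\subset\R^{n-1}$ with $|E|\le CT^{-\alpha}$ for which the following holds. If $F(z)\notin E$, then $\delta(z)>T^{-\beta}$ and
\begin{enumerate}
\item[(i)] $d(G^tz,z)>T^{-\beta}$ for $t_0\le|t|\le T$;
\item[(ii)] the set $\{|t|\le T:d(\pi G^tz,x)\le T^{-\beta}\}$ is covered by $N_0$ intervals of length $t_0$.
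\end{enumerate}
If no chamber is isochronous, and the constants may depend on $x$, we can also require
\begin{enumerate}
\item[(iii)] if $z\in S_x^*M$, then $d(\pi G^tz,x)>T^{-\beta}$ for $t_0\le|t|\le T$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $r=T^{-\alpha}$ and $c=F(z)$. We begin by letting $E$ be the $r$-neighborhood of $\Sigma$. We then enlarge it finitely many times by sets of measure $\mathcal O(r)$.

(i) Apply Lemma \ref{lem:times} with $W=\emptyset$, add its null set to $E$, and fix one family of tori over one $B$. Let $V$ be the span of the entries of $\tau$. For a vector with entries in $V$, let $\|\cdot\|$ be the largest norm of an entry. We claim that
\begin{equation}\label{eq:dio}
\|\tau_*k\|\ge C^{-1}|k|^{-N},\qquad k\in\Z^n\setminus0 .
\end{equation}
The kernel of the matrix $\tau_*(c)$ is $\R\omega(c)$. If the chamber is not isochronous, then by Remark \ref{rmk:iso} the linear map $v\mapsto\tau_*v$ from $\R^n$ to $V^{n-1}$ is injective, and \eqref{eq:dio} follows. If it is isochronous, this map has kernel $\R\omega$, so $\|\tau_*k\|\asymp\dist(k,\R\omega)$. By hypothesis there is $N$ with $\dist(t\omega,\Z^n)>t^{-N}$ for all large $t$. In particular $\R\omega\cap\Z^n=\{0\}$, and \eqref{eq:dio} follows again.

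By Lemma \ref{lem:one}, applied to the entries and the determinant of $\tau$, we may assume that $|\tau(c)^{-1}|\le T^{\beta_1}$ off $E$. Suppose that $d(G^tz,z)\le T^{-\beta_2}$ with $t_0\le|t|\le2T$, where $\beta_2$ is large. Lemma \ref{lem:nf}(a) gives
\[
te_1-s=\tau(c)k,\qquad k\in\Z^n,\quad |s|\le T^{\alpha A-\beta_2}<t_0 .
\]
Hence $0<|k|\le3T^{1+\beta_1}$ and $|\tau_*(c)k|\le T^{\alpha A-\beta_2}$. By Proposition \ref{prop:sub} and \eqref{eq:dio}, the values $c$ for which such a $k$ exists have measure at most
\[
CT^{n(1+\beta_1)}\big(T^{N(1+\beta_1)+\alpha A-\beta_2}\big)^\kappa .
\]
This is $\mathcal O(r)$ if $\beta_2$ is large, and we add these values to $E$. This proves (i) with exponent $\beta_2$, on the larger range $t_0\le|t|\le 2T$.

(ii) The compact set $E_x=F(S_x^*M\cap\{J\le r\})$ has measure $\mathcal O(r)$ by the area formula. By (S3), applied to $\partial E_x$, so does its $r$-neighborhood, uniformly in $x$. Add this neighborhood to $E$, and let $W_x=S_x^*M\cap\cR\cap\{J\ne0\}$.

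Suppose that $d(\pi G^tz,x)\le T^{-\beta}$, with $\beta$ large. There is $w_0\in S_x^*M$ within $CT^{-\beta}$ of $G^tz$. Then $|F(w_0)-c|<r$, so $J(w_0)>r$, and therefore $J(G^tz)\ge r/2$. Since $c\notin E_x$, Lemma \ref{lem:nf}(b) gives
\begin{equation}\label{eq:land}
\Phi^{te_1+s}z\in W_x\cap F^{-1}(c),\qquad |s|\le T^{\alpha A-\beta}.
\end{equation}
The set $W_x\cap F^{-1}(c)$ has at most $N_0$ points. If $t$ and $t'$ lead to the same point, then $d(G^tz,G^{t'}z)\le CT^{\alpha A-\beta}\le T^{-\beta_2}$. Part (i), applied at $G^{t'}z$, gives $|t-t'|<t_0$. This proves (ii).

(iii) Apply Lemma \ref{lem:times} with $W=W_x$ and add its null set to $E$. As before, we may assume that $|\tau^{-1}|,|\sigma|\le T^{\beta_3}$ off $E$. Suppose that (iii) fails for $z$ and $t$. Then $z=w_i(c)$, and the point in \eqref{eq:land} is $w_j(c)$, for some $i$ and $j$. Thus
\[
te_1+s=\sigma(c)+\tau(c)k,\qquad k\in\Z^n,\quad|k|\le CT^{1+2\beta_3}.
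\]
So the function $f_k=\sigma_*+\tau_*k$ satisfies $|f_k(c)|\le T^{\alpha A-\beta}$.

We claim that $f_k\not\equiv0$ on $B$. Otherwise $G^{\ell}w_i=w_j$ on $B$, where $\ell$ is the first entry of $\sigma+\tau k$. The form $\xi\,dx$ is invariant under the flow, equals $1$ on $H_1$, and vanishes on $S_x^*M$. Pulling it back by both sides gives $d\ell=0$. So $\ell$ is the constant $t+s_1\ne0$. Since $w_i(B)$ is open in $S_x^*M$, analyticity shows that $x$ is self-focal. But $x\notin Z$ because $W_x\neq\emptyset$, and this contradicts Lemma \ref{lem:focal}.

Let $V$ now be spanned by the entries of $\tau$ and $\sigma$. The affine map $v\mapsto\sigma_*+\tau_*v$ on $\R^n$ is injective, because the chamber is not isochronous. Hence the nonzero $f_k$, $k\in\Z^n$, have norms bounded below. By Proposition \ref{prop:sub}, the values $c$ at which (iii) fails lie in a set of measure at most $CT^{n(1+2\beta_3)}T^{\kappa(\alpha A-\beta)}$. This is $\mathcal O(r)$ for large $\beta$.
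\end{proof}

\section{Smoothed Spectral Measures at Long Times}\label{sec:long}

Call a family of symbols depending on a small parameter $r$ \emph{tame} if each of its $C^m$ norms is bounded by a constant times a power of $1/r$. The constants below depend on the symbols only through these bounds.

\begin{lem}\label{lem:prop}
Let $q,a,b$ be tame, with $\supp b\subset\cR_{r/2}$. If $|t|\le1/r$ and $\supp q\cap G^t(\supp b)=\emptyset$, then
\[
\|\Op(q)\Op(a)^*U(t)\Op(b)\|_{H^{-n}\to H^n}\le Cr^{-N}.
\]
\end{lem}

\begin{proof}
Taking principal symbols successively gives, for each $k\geq1$,
\[
i[P,\Op(b)]=\Op(H_1b)+\sum_{l=1}^{k-1}\Op(L_lb)\Lambda^{-l}+R_k(b).
\]
Here the $L_l$ are continuous linear operators on $C^\infty(S^*M)$ that do not increase supports, and $R_k$ is continuous into $\Psi^{-k}$. Define
\[
b_0(t)=b\circ G^{-t},\qquad b_j(t)=-\sum_{l=1}^j\int_0^t\big(L_lb_{j-l}(u)\big)\circ G^{u-t}\,du .
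\]
These symbols are supported in $G^t(\supp b)\subset\cR_{r/2}$, and they are tame by Lemma \ref{lem:nf}(c). They solve $(\partial_t+H_1)b_j=-\sum_lL_lb_{j-l}$. Hence $B_t=\sum_{j<2n}\Op(b_j(t))\Lambda^{-j}$ satisfies
\[
\partial_tB_t+i[P,B_t]=\sum_{j<2n}R_{2n-j}(b_j(t))\Lambda^{-j}=\mathcal O_{H^{-n}\to H^n}(r^{-N}).
\]
Integrating the derivative of $U(-t)B_tU(t)$ gives $U(t)\Op(b)=B_tU(t)+\mathcal O_{H^{-n}\to H^n}(r^{-N-1})$. Now apply \eqref{eq:disj} to each term of $\Op(q)\Op(a)^*B_t$.
\end{proof}

For an interval $I$, define the sets of nearly looping and nearly closed directions
\begin{align*}
\mathcal L_x(I,r)&=\{z\in S_x^*M:\ \delta(z)\le r\ \text{ or }\ d(\pi G^tz,x)\le r\text{ for some }t\in I\cup(-I)\},\\
\mathcal P(I,r)&=\{z\in S^*M:\ \delta(z)\le r\ \text{ or }\ d(G^tz,z)\le r\text{ for some }t\in I\}.
\end{align*}

\begin{prop}\label{prop:long}
There are $C,N$ such that the following holds. Let $r$ be small, let $I\subset[-1/r,1/r]$ be an interval of length at most one, and let $\psi\in C_c^\infty(I)$ satisfy $\|\psi\|_{C^{n+1}}\le1$. Then for $x\in M$ and $\lambda\ge1$,
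\begin{align}
\Big|\sum_j\wh\psi(\lambda_j-\lambda)|\phi_j(x)|^2\Big|&\le C\lambda^{n-1}\big(\mu_x(\mathcal L_x(I,r))+\lambda^{-1}r^{-N}\big),\label{eq:pt}\\
\Big|\sum_j\wh\psi(\lambda_j-\lambda)\Big|&\le C\lambda^{n-1}\big(\mu(\mathcal P(I,r))+\lambda^{-1}r^{-N}\big)^{1/2}.\label{eq:tr}
\end{align}
\end{prop}

\begin{proof}
Write $S=\wh\psi(P-\lambda)$, and note that $|\wh\psi(\nu)|\le C\langle\nu\rangle^{-n-1}$. By Lemma \ref{lem:nf}(c), there is a fixed power $\varrho$ of $r$ with the following property. If $\delta(z)>r$ and $d(z,z')\le2\varrho$, then $z'\in\cR_{r/2}$ and $d(G^tz,G^tz')\le r/8$ for $|t|\le1/r$.

For \eqref{eq:pt}, choose a tame $b$ with $0\le b\le1$, equal to $1$ on $S_x^*M\setminus\mathcal L_x(I,r)$ and supported within $\varrho$ of this set. With $a=1-b$,
\[
S=\Op(a)^*S\Op(a)+S\Op(b)+\Op(b)^*S\Op(a).
\]
By \eqref{eq:local}, the kernel of the first term at $(x,x)$ obeys the bound in \eqref{eq:pt}. Next take a tame $\chi\in C^\infty(M)$, supported within $r/2$ of $x$, with $\chi(x)=1$. For $t\in I$, the support of $\chi\circ\pi$ misses $G^{\pm t}(\supp b)$. By Lemma \ref{lem:prop}, the kernels of $\chi U(t)\Op(b)$ and $\chi\Op(a)^*U(-t)\Op(b)$ are $\mathcal O(r^{-N})$. Take the adjoint of the latter and integrate both against $\psi(t)e^{it\lambda}$. It follows that the other two terms contribute $\mathcal O(r^{-N})$ at $(x,x)$.

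For \eqref{eq:tr}, choose $\mathcal O(\varrho^{1-2n})$ tame functions $b_i\ge0$, supported in balls of radius $\varrho$ centered outside $\mathcal P(I,r)$, with $\sum b_i\le1$ and with equality outside $\mathcal P(I,r)$. Let $q_i$ be tame, equal to $1$ near $\supp b_i$, and supported in the doubled ball. Then $\supp q_i$ misses $G^t(\supp b_i)$ for $t\in I$. By Lemma \ref{lem:prop} and \eqref{eq:disj},
\[
\tr\big(S\Op(b_i)\big)=\tr\big(\Op(q_i)S\Op(b_i)\big)+\tr\big(S\Op(b_i)\Op(1-q_i)\big)=\mathcal O(r^{-N}).
\]
The sum over $i$ is again bounded by a power of $1/r$. Finally, with $a=1-\sum b_i$,
\[
|\tr(S\Op(a))|^2\le\sum_j|\wh\psi(\lambda_j-\lambda)|\cdot\sum_j|\wh\psi(\lambda_j-\lambda)|\,\|\Op(a)^*\phi_j\|^2 .
\]
We bound both factors by integrating \eqref{eq:local} over $M$.
\end{proof}

\section{Tauberian Arguments and Proofs of Theorems \ref{thm:global} and \ref{thm:point}}\label{sec:taub}

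\subsection{Tauberian Lemma}
Let $m$ and $w_j$ be as in \eqref{eq:smooth}, and put
\[
\omega_l(\lambda)=\lambda^{1-n}\sup\Big\{\Big|\sum_jw_j\wh\psi(\lambda_j-\lambda)\Big|:\ \psi\in C_c^\infty(I_l),\ \|\psi\|_{C^{n+1}}\le1\Big\}.
\]

\begin{lem}\label{lem:taub}
Let $0<\ve<1$, and suppose that $\sum_{|l|\le\lambda^\ve}\omega_l(\lambda)\le C_0$ for large $\lambda$. Then, for such $\lambda$,
\[
\sum_{|\lambda_j-\lambda|\le\eta}w_j\le CC_0\,\eta\lambda^{n-1},\qquad\lambda^{-\ve}\le\eta\le1 .
\]
If also $\sum_{2\le|l|\le\lambda^\ve}\omega_l(\lambda)=\mathcal O(\lambda^{-\ve})$, then $m(\lambda)=c\lambda^n+\mathcal O(\lambda^{n-1-\ve})$.
\end{lem}

\begin{proof}
Fix a partition of unity subordinate to the $I_l$, made of translates of one function. Take $\psi\in C_c^\infty(-t_0/2,t_0/2)$ with $\wh\psi\ge0$ and $\wh\psi\ge1$ on $[-1,1]$. The function $\wh\psi(\cdot/\eta)$ is the Fourier transform of $\eta\psi(\eta t)$. The partition splits the latter into pieces with $|l|\le\lambda^\ve$, each of $C^{n+1}$ norm $\mathcal O(\eta)$. This gives the first assertion.

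Let $T=\lambda^\ve/6$ and $\rho_T=T\rho(T\cdot)$. The first assertion for $|\nu|\le1$, and \eqref{eq:local} for $|\nu|\ge1$, give
\[
|m(\lambda)-m(\lambda-\nu)|\le C(|\nu|+T^{-1})(\lambda+|\nu|)^{n-1}.
\]
Integrating against $|\rho_T(\nu)|$ shows that $m(\lambda)-m*\rho_T(\lambda)=\mathcal O(\lambda^{n-1}/T)$. On the other hand,
\[
m*\rho_T(\lambda)-m*\rho(\lambda)=\sum_jw_j\wh\psi_T(\lambda_j-\lambda),\qquad\psi_T(t)=\frac{\wh\rho(t/T)-\wh\rho(t)}{2\pi it}.
\]
The function $\psi_T$ is bounded in $C^{n+1}$ uniformly in $T$, and it is supported in $2t_0\le|t|\le3t_0T$. Only pieces with $2\le|l|\le\lambda^\ve$ occur, so the sum is $\mathcal O(\lambda^{n-1-\ve})$. Now use \eqref{eq:smooth}.
\end{proof}

\subsection{Final steps of the upper bounds}
Assume that no chamber is nearly periodic. Let $\kappa$ be as in Lemma \ref{lem:pull}. Apply Proposition \ref{prop:ret} with $\alpha\kappa\ge4$ and $T=\lambda^\ve$, and put $r=T^{-\beta}$. Choose $\ve$ so small that $\lambda^{-1}r^{-N}\le T^{-4}$, with $N$ as in Proposition \ref{prop:long}. Note that $I_l\subset[-T,T]$ for $|l|\le T$, and that $|t|\geq t_0$ on $I_l$ for $|l|\ge2$. By \eqref{eq:local}, every $\omega_l(\lambda)$ is $\mathcal O(1)$.

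Take $w_j=1$. For $2\le|l|\le T$, Proposition \ref{prop:ret}(i) gives $\mathcal P(I_l,r)\subset F^{-1}E$, which has measure $\mathcal O(T^{-4})$. By \eqref{eq:tr}, $\omega_l(\lambda)=\mathcal O(T^{-2})$. Lemma \ref{lem:taub} yields the power saving in Theorem \ref{thm:global}.

Take $w_j=|\phi_j(x)|^2$ with $x\in K$. By Proposition \ref{prop:ret}(ii), a point of $S_x^*M\setminus F^{-1}E$ lies in at most $CN_0$ of the sets $\mathcal L_x(I_l,r)$ with $|l|\le T$. So \eqref{eq:pt} gives $\sum_{|l|\le T}\omega_l(\lambda)\le CN_0+CT^{-3}$, uniformly on $K$. Lemma \ref{lem:taub} proves Theorem \ref{thm:point}(a), since the case of bounded $\lambda$ is trivial.

Finally, suppose that no chamber is isochronous, and take $K=\{x\}$. Proposition \ref{prop:ret}(iii) gives $\mathcal L_x(I_l,r)\subset F^{-1}E$ for $2\le|l|\le T$. For these $l$ we get $\omega_l(\lambda)=\mathcal O(T^{-4})$, and Theorem \ref{thm:point}(b) follows. \qed

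\subsection{The converse in Theorem \ref{thm:global}}
Suppose that a chamber is nearly periodic. Apply Proposition \ref{prop:qm} to one of its tori, where $h(I)=\omega\cdot I$. Fix $N\ge2$. There are arbitrarily large $t$, and $q\in\Z^n$, with $|t\omega-q|\le t^{-2N}$. Put $L=t^N$.

The set $\{k\in\Gamma\cap\Z^n:L\le|k|\le2L\}$ has at least $L^n/C$ elements, and the integer $q\cdot k$ takes at most $CtL$ values on it. So $q\cdot k$ is constant on a subset with at least $L^{n-1-1/N}/C$ elements. On this subset the numbers $2\pi\omega\cdot(k+\vartheta)$ lie within $C/L$ of a single $\lambda\asymp L$. The corresponding $u_k$ are linearly independent, and $\|(P-\lambda)u\|\le CL^{-1}\|u\|$ on their span. Hence $[\lambda-C/L,\lambda+C/L]$ contains at least $L^{n-1-1/N}/C$ eigenvalues.

The Weyl term changes by only $\mathcal O(L^{n-2})$ across this interval. Therefore $R(\lambda)\ne o(\lambda^{n-1-1/N})$. Since $N$ is arbitrary, there is no power saving. \qed

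\section{Proofs of Theorem \ref{thm:surf} and Corollary \ref{cor:torus}}\label{sec:surf}

Now $n=2$, so $F$ is scalar and $\Sigma$ is finite. Each chamber $U$ is a family of tori $T_c$ over an interval $c_-<c<c_+$. Its two \emph{ends} $\overline U\cap F^{-1}(c_\pm)$ are compact, connected and invariant.

\subsection{Isochronous chambers}
Pries \cite{Pri07} showed that an equicontinuous geodesic flow on a closed surface is periodic. Here we have information on one chamber only, and we must propagate it. Call an isochronous chamber \emph{irrational} if its frequencies $\omega_1,\omega_2$ are rationally independent. Such a chamber contains no closed orbit.

\begin{lem}\label{lem:end1}
If an end $\cK$ of an irrational chamber $U$ contains a closed orbit $\gamma$, then $\cK=\gamma$ and $\overline U$ is a neighborhood of $\gamma$.
\end{lem}

\begin{proof}
Let $X=F^{-1}(c_0)$ be the level containing $\cK$. Let $D$ be a small open analytic disk transverse to the flow and centered at $z_0\in\gamma$. If $z_0$ is isolated in $D\cap X$, then $\gamma$ is a component of $X$, so $\cK=\gamma$. A thin punctured tube around $\gamma$ is connected, lies in $\cR$ and meets $U$. It therefore lies in $U$, and we are done.

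Suppose that $z_0$ is not isolated. Shrink $D$ so that $F(\overline D)\cap\Sigma=\{c_0\}$ and $(t,z)\mapsto G^tz$ is injective on $[0,t_1]\times D$ for some $t_1>0$. By the local conic structure of analytic sets, we may also assume that each point of $D\cap X$ is joined to $\partial D$ within $\overline D\cap X$. For $c\ne c_0$, the components of $D\cap F^{-1}(c)$ are then smooth open arcs. Indeed, a circle would enclose a critical point of $F|_D$, and so would separate a point of $X$ from $\partial D$.

On each $T_c\subset U$ consider the closed form $\nu=\omega_1d\theta_2-\omega_2d\theta_1$, whose kernel is the direction of the flow. It does not vanish along the arcs of $D\cap T_c$. The flow box over such an arc is embedded in a torus of area one, so
\begin{equation}\label{eq:flux}
\int_{\rm arc}|\nu|\le1/t_1 .
\end{equation}

Let $\Pi$ be the Poincar\'e map of $\gamma$. By (S1), there is a bound $N_1$ for the number of components of $D'\cap F^{-1}(c)$, over all $c$ and all concentric disks $D'\subset D$. Fix a concentric disk $D_1$ such that $\Pi,\dots,\Pi^{N_1}$ are defined near $\overline{D_1}$, with values in $D$. For $1\le m\le N_1$, let $O_m$ be the set of $w\in U\cap D_1$ such that $w$ and $\Pi^mw$ lie on the same arc. By Hardt's theorem, $O_m$ is subanalytic.

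For $w\in O_m$, let $f_m(w)$ be the integral of $\nu$ over the subarc from $w$ to $\Pi^mw$. It is continuous in $w$, and it is nonzero since $\Pi^mw\neq w$. Closing the subarc with an orbit segment shows that $f_m(w)\in\omega_1\Z+\omega_2\Z$, a countable set. So $f_m$ is constant on each of the finitely many components of $O_m$. Hence $|f_m|\ge f_0$ for some $f_0>0$ and all $m\le N_1$.

Let $q>1/(f_0t_1)$ be an integer. Choose $D'\subset D_1$ so small that $\Pi^j$ is defined on $D'$, with values in $D$, for $j\le N_1q$. Choose $z\in U\cap D'$ so close to $z_0$ that $z,\Pi z,\dots,\Pi^{N_1}z\in D'$. Two of these points, $w$ and $\Pi^mw$, are joined by an arc $\zeta$ in $D'\cap T_c$, where $c=F(z)$. The arcs $\zeta,\Pi^m\zeta,\dots,\Pi^{(q-1)m}\zeta$ form a path inside one arc of $D\cap T_c$. By Stokes' theorem, $\nu$ has the same integral over each of them. The total has absolute value at least $qf_0$, which contradicts \eqref{eq:flux}.
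\end{proof}

\begin{lem}\label{lem:end2}
If an end $\cK$ of an irrational chamber $U$ contains no closed orbit, then a neighborhood of $\cK$ is covered by closures of irrational chambers.
\end{lem}

\begin{proof}
Let $X=F^{-1}(c_0)\supset\cK$. Call a point of $X$ \emph{good} if near it $F-c_0=\pm u^m$, with $u$ analytic and $du\ne0$. Every real point at which the reduced complex zero set of $F-c_0$ is smooth is good. So the remaining points form a compact invariant set that lies locally in analytic sets of dimension at most one. This set has finite length, and therefore consists of closed orbits. Hence every point of $\cK$ is good.

Near a point of $\cK$, one of the half-balls $\{\pm u>0\}$ lies in $U$, so $\cK$ coincides with $\{u=0\}$ there. Thus $\cK$ is a closed surface carrying a flow with no fixed points or closed orbits. By Kneser's theorem it is a torus. It is two-sided, because $S^*M$ is orientable. So $u=\pm|F-c_0|^{1/m}$, with the sign determined by the side, is an analytic first integral near $\cK$ with $du\ne0$.

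For the integrals $(p_1,p_1u)$, the torus $\cK$ is regular, so the frequency vector is analytic in $u$ near $u=0$. This vector is the rotation vector of the flow, and does not depend on the choice of integrals. It is constant on one side of $\cK$, hence on both.
\end{proof}

\subsection{Final steps of the proof of Theorem \ref{thm:surf}}
Suppose that a chamber is isochronous. If it is not irrational, then some $G^\ell$ with $\ell>0$ is the identity on it. By analyticity all geodesics are closed, contrary to hypothesis. If it is irrational, Lemmas \ref{lem:end1} and \ref{lem:end2} show that the union of the closures of the irrational chambers is open, and that it contains only finitely many closed orbits. This union is also closed, so it is all of $S^*M$. But every closed surface has infinitely many closed geodesics. This is classical if the fundamental group is infinite, and follows from \cite{Fra92,Ban93} otherwise. So no chamber is isochronous.

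By Lemma \ref{lem:focal}, every self-focal point lies in $Z$. Conversely, let $x\in Z$. Then $F$ is constant on the circle $S_x^*M$. So $\Psi(t,z)=G^tz$ maps $\R\times S_x^*M$ into one level $X$ of $F$. This level is a compact analytic set of dimension at most two, and it has finite area.

Assume that $x$ is not self-focal. By the first variation formula, $t$ is constant on every arc in the analytic set $\{(t,z):t\ne0,\ \pi G^tz=x\}$. A nontrivial arc would make $x$ self-focal, so this set is countable. Hence $\Psi$ is injective off countably many lines $\R\times\{z\}$. The vector $\partial_z\Psi$ lies in the kernel of $\xi\,dx$, which is uniformly transverse to $\partial_t\Psi=H_1$. The area formula now gives
\[
\int_\R\operatorname{length}\big(G^t(S_x^*M)\big)\,dt\le C\operatorname{area}(X)<\infty .
\]
On the other hand, the image of $\pi_2(M)\to\pi_1(S^*_xM)=\Z$ is $0$ or $2\Z$, so the fiber circle is not contractible in $S^*M$. The lengths are therefore bounded below by a positive constant. This contradiction finishes the proof. \qed

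\subsection{Proof of Corollary \ref{cor:torus}}
If $x$ is self-focal, then in the universal cover all geodesics from a lift of $x$ meet at one point at time $|\ell|$. None of them minimizes beyond that time, so the cover is compact. Thus the torus and the Klein bottle have no self-focal points. Their geodesics cannot all be closed either: by Baire's theorem and analyticity the flow would be periodic, and every point would be self-focal. Theorem \ref{thm:surf} now applies with $Z=\emptyset$. \qed

\end{document}
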